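\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
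\DeclareMathOperator{\SL}{SL}

\title[Short sums of trace functions with finite monodromy]{Short sums of trace functions with finite monodromy below the P\'olya--Vinogradov range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that trace functions with bounded finite monodromy over a prime field $\F_p$ satisfy a nontrivial bound on every interval of length at least $p^{1/3+\varepsilon}$, while completion requires length about $p^{1/2}$. More precisely, in any cover of the projective line of bounded degree and genus, many points of such an interval fail to split. In particular, the Legendre symbol of any squarefree polynomial of bounded degree changes sign there, and every elliptic curve over $\F_p$ has a point with abscissa at most $p^{1/3+\varepsilon}$. The same holds for sumsets of arbitrary sets. The proof develops Cochrane's recent form of Stepanov's method, through a zero estimate on arbitrary powers of a curve.
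\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be a prime. Given $t:\F_p\to\C$ and $I\subset\F_p$, we write
\[S(t,I)=\sum_{x\in I}t(x).\]
Suppose that $I$ is an interval and that $t$ is the trace function of a geometrically irreducible and nontrivial $\ell$-adic sheaf of weight $0$ and bounded conductor, other than an Artin--Schreier sheaf. Completion and the Riemann hypothesis over finite fields give $S(t,I)\ll\sqrt p\log p$, and Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite{FKM+17} proved that $S(t,I)=o(|I|)$ as soon as $|I|/\sqrt p\to\infty$. Going below this \emph{P\'olya--Vinogradov range} is a basic open problem. For a general $t$, it is not even known that $t$ is nonconstant on every interval of length $o(\sqrt p)$.

\subsection{Intervals and sumsets}
More is known when the origin varies. Extending work of Davenport--Erd\H os \cite{DE52} and Lamzouri \cite{Lam13}, Perret-Gentil \cite{PG17} showed for large classes of trace functions that $S(t,I+x)/\sqrt{|I|}$ is asymptotically Gaussian when $x$ runs over $\F_p$ and $|I|\to\infty$ with $|I|=p^{o(1)}$. The square root reappears when $x$ is confined to a smaller set: for the Legendre symbol, Nosal \cite{Nos25} can take $x\le p^{1/2+\varepsilon}$, and records the range $x\le p^{1/2-c}$ as open.

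We will consider single intervals together with the sums
\[\sum_{x\in A}S(t,B+x)=\sum_{a\in A}\sum_{b\in B}t(a+b),\]
for arbitrary $A,B\subset\F_p$. The classical bound for these is nontrivial when $|A||B|$ is larger than $p$.

\begin{example}\label{ex:subfield}
In $\F_q$ with $q=p^2$ odd, the quadratic character equals $1$ on $\F_p^\times$, and $\F_p=\F_p+\F_p$ has $q^{1/2}$ elements. Hence, an argument that is valid over all finite fields cannot treat sumsets of smaller sets.
\end{example}

\subsection{The case of Dirichlet characters}
For $t=\chi\circ f$, with $\chi$ a nontrivial character modulo $p$ and $f$ a polynomial, the following results go beyond the square root:
\begin{itemize}[leftmargin=*]
\item When $f$ is linear, Burgess \cite{Bur57} obtained cancellation on intervals of length $p^{1/4+\varepsilon}$, using the multiplicativity of $\chi$. He later obtained small savings for certain fixed polynomials with integer coefficients, such as products of linear factors \cite{Bur63}.
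\item Hanson and Petridis \cite{HP21} used Stepanov's method \cite{Ste69} to show that if $\chi$ has order $d$ and takes a single nonzero value on $A+B$, then $|A||B|\le(p-1)/d$.
\item Under the same assumption, Cochrane \cite{Coc26} recently proved that $\min(|A|,|B|)\ll p^{2/5}$. This is the starting point of our work.
\end{itemize}
There are further results in several variables (see \cite{Chu26,FSX26}), and Sawin and Shusterman \cite{SS25} come close to square-root cancellation in the analogous problem over $\F_q[u]$ for large $q$. To our knowledge, no nontrivial bound below the square root was available in one variable for a general $f$, for instance for $f=X^3+aX+b$.

\subsection{Generalization to trace functions}
In this article, we lower the exponent from $1/2$ to $1/3$ for all trace functions whose monodromy group is finite of bounded order, abelian or not. For the Legendre symbol, the result reads:

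\begin{theorem*}
Let $d\ge1$ and $0<\varepsilon<1/6$. There exists $c=c(d,\varepsilon)>0$ such that for every large enough prime $p$, every nonconstant squarefree $f\in\F_p[X]$ of degree at most $d$ and every interval $I\subset\F_p$ with $p^{1/3+\varepsilon}\le|I|\le p^{1/2}$,
\[\Bigg|\sum_{x\in I}\left(\frac{f(x)}{p}\right)\Bigg|\le|I|\left(1-c\Big(\frac{|I|^2}{p}\Big)^{\varepsilon}\right).\]
More precisely, the symbol takes each of the values $1$ and $-1$ at least $c|I|(|I|^2/p)^\varepsilon$ times on $I$.
\end{theorem*}

The saving is small. We do \emph{not} prove that the sum is $o(|I|)$, and the distribution problem in \cite{Nos25} remains open. Section \ref{sec:statements} contains the general statements.

\subsubsection{Examples}\label{subsubsec:examples}
For $p$ large and any interval $I$ of length at least $p^{1/3+\varepsilon}$, we will see that:
\begin{enumerate}[label=(\alph*)]
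\item Every elliptic curve $y^2=x^3+ax+b$ over $\F_p$ has a rational point with $x\in I$.
\item If $F\in\F_p[X,Y]$ is absolutely irreducible, of bounded degree and of degree at least $2$ in $Y$, then $F(x,Y)$ does not split completely for some $x\in I$.
\item In a geometrically connected Galois cover of $\PP^1$ of bounded degree and genus, the Frobenius classes at the points of $I$ generate the Galois group.
\end{enumerate}

\section{Statement of the results}\label{sec:statements}

\subsection{Covers and trace functions}

\begin{definition}
A \emph{cover of complexity at most $M$} is a morphism $\pi:\Cc\to\PP^1$ over $\F_p$, where $\Cc$ is a smooth projective geometrically connected curve of genus at most $M$, and $2\le\deg\pi\le M$. A point $x\in\F_p$ \emph{splits} if $\pi^{-1}(x)$ consists of $\deg\pi$ distinct points, all rational over $\F_p$.
\end{definition}

We use the terminology of \cite[Section 2]{PG17} for sheaves. Thus, an $\ell$-adic sheaf $\Fc$ over $\F_p$ is given by a representation of the absolute Galois group of $\F_p(z)$. Its trace function $t_\Fc(x)$ is the trace of the Frobenius at $x$ on the invariants under inertia, and its conductor bounds its rank and its number of singularities.

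\begin{definition}
The sheaf $\Fc$ is \emph{$M$-bounded} if it is not geometrically trivial, its conductor is at most $M$, and its arithmetic monodromy group is finite of order at most $M$.
\end{definition}

The trivial bound for such a sheaf is $|t_\Fc(x)|\le\rank(\Fc)$.

\subsection{Sumsets}

\begin{theorem}\label{thm:sumsets}
Let $k,M\ge2$ be integers. There exist $c,C>0$, depending only on $k$ and $M$, with the following property. Let $p$ be a prime, let $N$ be an integer with
\begin{equation}\label{eq:range}
Cp^{k/(3k-1)}\le N\le p^{1/2},
\end{equation}
and let $A,B\subset\F_p$ have at least $N$ elements each. Put $\sigma=c(N^2/p)^{1/(k-1)}$.
\begin{enumerate}
\item\label{item:sumsets1} In any cover of complexity at most $M$, the point $a+b$ does not split for at least $\sigma|A||B|$ pairs $(a,b)\in A\times B$.
\item\label{item:sumsets2} For any $M$-bounded sheaf $\Fc$ over $\F_p$,
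\[\Big|\sum_{a\in A}\sum_{b\in B}t_\Fc(a+b)\Big|\le(1-\sigma)\rank(\Fc)|A||B|.\]
\end{enumerate}
\end{theorem}

The exponent in \eqref{eq:range} is $2/5$ for $k=2$, as in \cite{Coc26}, and tends to $1/3$ as $k\to\infty$.

\subsection{Intervals}

\begin{theorem}\label{thm:intervals}
Let $M\ge2$ and $0<\varepsilon<1/6$. There exists $c=c(M,\varepsilon)>0$ such that the following holds for $p$ large enough in terms of $M$ and $\varepsilon$. Let $I\subset\F_p$ be an interval with $p^{1/3+\varepsilon}\le|I|\le p^{1/2}$, and put $\sigma=c(|I|^2/p)^\varepsilon$.
\begin{enumerate}
\item\label{item:intervals1} In any cover of complexity at most $M$, at least $\sigma|I|$ points of $I$ do not split.
\item\label{item:intervals2} For any $M$-bounded sheaf $\Fc$ over $\F_p$, we have
\[|S(t_\Fc,I)|\le(1-\sigma)\rank(\Fc)|I|.\]
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}[leftmargin=*]
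\item The estimates are uniform in the position of $I$ and in the coefficients of the cover.
\item We always have $\sigma\ge cp^{-\varepsilon/3}$. For $|I|\ge\kappa\sqrt p$ with $\kappa>0$ fixed, however small, we save a positive proportion of the trivial bound.
\item The proof does not use the Riemann hypothesis for curves. It does not apply to sheaves with infinite monodromy, such as Kloosterman sheaves.
\end{enumerate}
\end{remarks}

\section{Auxiliary functions}\label{sec:auxiliary}

Until the end of Section \ref{sec:zero}, implied constants depend only on $k$ and $M$, and $p$ is large in terms of these. This is no restriction, since \eqref{eq:range} forces $p\ge C^{10}$.

\subsection{Reduction to Galois covers}
To prove Theorem \ref{thm:sumsets} \eqref{item:sumsets1}, we may assume that some point splits. Let $L_0$ be the Galois closure of $\F_p(\Cc)$ over $\F_p(z)$, with group $G$ of order $n\le M!<p$. The two extensions have the same branch points and the same split points (see \cite[Section 3.9]{Sti09}). In particular, $L_0$ has a place of degree one, so its field of constants is $\F_p$. All ramification is tame, and the Riemann--Hurwitz formula bounds the number of branch points, and then the genus of $L_0$, in terms of $M$. We may thus assume that $L_0=\F_p(\Cc)$.

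Let $K=\overline{\F}_p$ and $L=KL_0$, a Galois extension of $K(z)$ with group $G$ and trace $\Tr$. We let $\Sigma\subset K$ be the set of finite branch points, and
\[m=|\Sigma|,\qquad\varphi(z)=\prod_{\rho\in\Sigma}(z-\rho).\]
By a \emph{ramified place}, we mean a place $P$ of $L$ above some $\rho\in\Sigma$. At such a place, we fix an expansion of the elements of $L$ as series in $\zeta=z-\rho$ with exponents in $\frac1n\Z$, and a generator $\gamma_P$ of the inertia group. An exponent is \emph{fractional} if it is not an integer. The operator $\gamma_P-1$ removes the terms with integral exponent and multiplies the others by nonzero constants.

When differentiating, we read exponents in $K$. We will often use that
\begin{equation}\label{eq:nonzero}
\text{a number }\lambda\in\tfrac1n\Z\text{ with }0<|\lambda|<p/n\text{ is nonzero in }K.
\end{equation}

\subsection{Functions on the curve}
Let $\Oc$ be the integral closure of $K[z]$ in $L$. For $e\ge0$, we put
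\begin{align*}
\Oc_e&=\{h\in\Oc: h/z^e\text{ has no pole above }\infty\},\\
U_e&=\{h\in\Oc_e:\Tr h=0\}.
\end{align*}
Let $U_e^\flat$ be the space of $h\in U_e$ whose expansions at the ramified places contain no exponent $\mu$ with $0<\mu<1$. It has codimension at most $mn$ in $U_e$.

\begin{lemma}\label{lemma:curve}
\begin{enumerate}
\item\label{item:curve1} If $h\in L$ is nonzero and $\Tr h=0$, then $(\gamma_P-1)h\neq0$ for some ramified place $P$. In particular, $m\ge1$.
\item\label{item:curve2} We have $\dim\Oc_e\le ne+1$, and a nonzero element of $\Oc_e$ has at most $ne$ zeros above finite points, with multiplicities.
\item\label{item:curve3} The derivation $d/dz$ maps $U_e^\flat$ into $U_e$, and $\varphi^rh^{(r)}\in U_{e+mr}$ for $h\in U_e$, $r\ge0$.
\item\label{item:curve4} For some $e_0\ll1$, there exist a basis $\omega_1,\dots,\omega_n\in\Oc_{e_0}$ of $L$ over $K(z)$ and a nonzero element $w_0\in U_{e_0}\cap L_0$.
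\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{item:curve1} The field fixed by all the $\gamma_P$ is a tame extension of $K(z)$, unramified outside $\infty$, so it is $K(z)$ by the Riemann--Hurwitz formula. If $h$ belongs to it, then $nh=\Tr h=0$.

\eqref{item:curve2} The polar divisor of $z^e$ has degree $ne$.

\eqref{item:curve3} Differentiation commutes with the trace, does not increase poles above $\infty$, and creates no pole at a finite unramified place. At a ramified place, the only negative exponents of $h'$ are the $\mu-1$ with $0<\mu<1$. This gives the first claim and the case $r=1$. The general case follows from
\[\varphi^{r+1}h^{(r+1)}=\varphi\cdot(\varphi^rh^{(r)})'-r\varphi'\varphi^rh^{(r)}.\]

\eqref{item:curve4} By the Riemann--Roch theorem, $\Oc_{e_0}$ surjects onto the functions on a given unramified finite fibre for some $e_0\ll1$. This space has a basis in $L_0$, from which we choose $\omega_1,\dots,\omega_n$ with independent restrictions to the fibre. They are then independent over $K(z)$. Take $w_0=n\omega_j-\Tr\omega_j$, where $\omega_j\notin K(z)$.
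\end{proof}

\subsection{Functions on powers of the curve}
Tensor products are over $K$ unless stated otherwise. We write $z_i$ for the function $z$ in the $i$th factor of $L^{\otimes k}$, and $\partial_i$ for the corresponding derivation. With $x$ a further variable, let
\[\Rc_k=K(x)\otimes L^{\otimes k},\qquad\theta=\partial_1+\dots+\partial_k,\qquad D=\partial_x+\theta,\qquad u_i=z_i-x.\]
The ring $\Rc_k$ is a domain because $K$ is algebraically closed, and $Du_i=0$. Our auxiliary functions will be built from the spaces
\[V_k(e,R)=\sum_{r=0}^R\theta^r\big(U_e^{\otimes k}\big)\subset L^{\otimes k}.\]

\begin{lemma}\label{lemma:V}
Let $1\le e\le R$.
\begin{enumerate}
\item\label{item:V1} $\dim V_k(e,R)\ll e^{k-1}R$.
\item\label{item:V2} If $Q\in K[z_1,\dots,z_k]$ has degree at most $e$ in each variable, then $QV_k(e,R)\subset V_k(2e,R)$.
\item\label{item:V3} $(\varphi(z_1)\cdots\varphi(z_k))^RV_k(e,R)\subset U_{e+mR}^{\otimes k}$.
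\end{enumerate}
\end{lemma}
\begin{proof}
The subspace $(U_e^\flat)^{\otimes k}$ has codimension $O(e^{k-1})$ in $U_e^{\otimes k}$, and $\theta$ maps it into $U_e^{\otimes k}$. Hence, $\dim V_k(e,r)-\dim V_k(e,r-1)\ll e^{k-1}$ for $r\ge1$, which gives \eqref{item:V1}. For \eqref{item:V2}, use
\[Q\,\theta^rf=\sum_{j}(-1)^j\binom rj\theta^{r-j}\big((\theta^jQ)f\big).\]
Finally, \eqref{item:V3} follows from Lemma \ref{lemma:curve} \eqref{item:curve3}.
\end{proof}

The gain of a factor $e$ in \eqref{item:V1} over the obvious bound $e^kR$ is what allows us to pass the square root.

\subsection{Leaves}
For $\bb\in\F_p^k$, we say that $F\in\Rc_k$ \emph{vanishes on the leaf $\bb$} if it lies in the ideal $(u_1-b_1,\dots,u_k-b_k)$. This ideal is stable under $D$. The quotient by it is the tensor product over $K(x)$ of $k$ copies of $L$, with $z=x+b_i$ in the $i$th copy.

For $\bj\in\{1,\dots,n\}^k$, define a $K(x)$-linear map $\tau_{\bb,\bj}:\Rc_k\to K(x)$ by
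\[\tau_{\bb,\bj}(h_1\otimes\dots\otimes h_k)=\prod_{i=1}^k\big(\Tr(\omega_{j_i}h_i)\big)(x+b_i).\]
Since the trace form is nondegenerate, $F$ vanishes on the leaf $\bb$ if and only if $\tau_{\bb,\bj}(F)=0$ for all $\bj$. Put $\varphi_\bb(x)=\prod_i\varphi(x+b_i)$. By Lemma \ref{lemma:V} \eqref{item:V3}, if $1\le e\le R$ and $F\in V_k(e,R)$, then
\begin{equation}\label{eq:degree}
\varphi_\bb^R\,\tau_{\bb,\bj}(F)\text{ is a polynomial in }x\text{ of degree }O(R).
\end{equation}

\begin{definition}
A \emph{box of side $\beta$} is a product $\bB=B_1\times\dots\times B_k$ of subsets of $\F_p$ with $\beta$ elements each. It is \emph{separated} if $B_i-B_j$ does not meet $\Sigma-\Sigma$ when $i\ne j$. An element of $\Rc_k$ \emph{vanishes on $\bB$} if it vanishes on every leaf $\bb\in\bB$. A point $x_0\in K$ is \emph{regular} for $\bB$ if no $x_0+B_i$ meets $\Sigma$.
\end{definition}

\begin{lemma}\label{lemma:lowdegree}
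If $e+e_0<\beta$, then no nonzero element of $K(x)\otimes\Oc_e^{\otimes k}$ vanishes on a box of side $\beta$.
\end{lemma}
\begin{proof}
Let $F$ vanish on $\bB$. Applying $\Tr(\omega_{j_i}\,\cdot\,)$ in the $i$th factor for every $i$ gives a polynomial in $K(x)[z_1,\dots,z_k]$ of degree less than $\beta$ in each variable. It vanishes on $\prod_i(x+B_i)$, so it is zero. As this holds for all $\bj$, we get $F=0$.
\end{proof}

\subsection{Interpolation determinants}
Let $x_0$ be regular for $\bB$, let $\bb\in\bB$, and let $\bP\in\Cc(K)^k$ be \emph{above $x_0+\bb$}, meaning that $z(P_i)=x_0+b_i$ for all $i$. We expand the $i$th factor at $P_i$ in powers of $z_i-x_0-b_i$, and substitute $x-x_0$ for this parameter. This defines a homomorphism
\[\Rc_k\to K((x-x_0)),\qquad F\mapsto F_{\bb,\bP},\]
which sends $u_i$ to $b_i$ and turns $D$ into $d/dx$. Moreover,
\begin{equation}\label{eq:tracelocal}
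\tau_{\bb,\bj}(F)=\sum_{\bP\text{ above }x_0+\bb}\big((\omega_{j_1}\otimes\dots\otimes\omega_{j_k})F\big)_{\bb,\bP}.
\end{equation}

For $h\in V_k(e,R)$ and $1\le J\le p$, let
\[\mathcal T_{x_0}^J(h)=\sum_{r<J}\frac{(x_0-x)^r}{r!}\,\theta^rh.\]
By Taylor's formula, which can be checked on each power of $x-x_0$, we have
\begin{equation}\label{eq:taylor}
\mathcal T_{x_0}^J(h)_{\bb,\bP}\equiv h(\bP)\pmod{(x-x_0)^J}.
\end{equation}

\begin{lemma}\label{lemma:determinant}
Let $F_1,\dots,F_d\in\Rc_k$ be such that no nontrivial $K(x)$-linear combination of them vanishes on $\bB$. Assume that, for some $R\ge0$, all the $\varphi_\bb^R\tau_{\bb,\bj}(F_\nu)$ with $\bb\in\bB$ are polynomials of degree at most $\Delta_\nu$.

Let $X$ be a finite set of regular points. Assume that for each $x_0\in X$, there are at least $s$ vectors $v\in K[x]^d$, with linearly independent values at $x_0$, such that
\[\Big(\sum_\nu v_\nu F_\nu\Big)_{\bb,\bP}\equiv0\pmod{(x-x_0)^J}\]
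for all $\bb\in\bB$ and all $\bP$ above $x_0+\bb$. Then $|X|sJ\le\sum_\nu\Delta_\nu$.
\end{lemma}
\begin{proof}
The matrix $(\varphi_\bb^R\tau_{\bb,\bj}(F_\nu))$, with rows indexed by $(\bb,\bj)$, has rank $d$. Choose a $d\times d$ submatrix $\mathcal M$ with $\det\mathcal M\ne0$, so that $\deg\det\mathcal M\le\sum\Delta_\nu$. For $x_0\in X$, complete the vectors $v$ to a polynomial matrix $\mathcal N$ that is invertible at $x_0$. By \eqref{eq:tracelocal}, at least $s$ columns of $\mathcal{MN}$ are divisible by $(x-x_0)^J$. Thus, $\det\mathcal M$ vanishes to order at least $sJ$ at $x_0$.
\end{proof}

\section{Sumsets and intervals (Theorems \ref{thm:sumsets} and \ref{thm:intervals})}\label{sec:main}

\subsection{Strategy and comparison with other approaches}
A function $w$ defined over $\F_p$ satisfies $w^p=w$ at rational points, while $w^p$ has zero derivative. Near a rational point, $w^p$ is therefore approximated to high order by a combination of derivatives of $w$. This is the basis of Stepanov's method.

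For the function $(x+u)^{(p-1)/d}$, Cochrane \cite{Coc26} proceeds as follows:
\begin{enumerate}
\item He takes the product of two translates and multiplies its derivatives by polynomials in the shifts. A recurrence shows that these span an unexpectedly small space, and he deduces an identity on $B\times B$.
\item Differentiating this identity, he obtains enough relations to extract one with coefficients of small degree.
\item He excludes the latter by studying its poles and using a Wronskian bound of Guruswami and Kopparty \cite{GK16}.
\end{enumerate}
We keep this outline, and Lemmas \ref{lemma:V} \eqref{item:V1} and \ref{lemma:siegel} are generalizations of his first two steps. The differences are the following:
\begin{itemize}[leftmargin=*]
\item Explicit binomial identities are not available on a general curve. They are replaced by the spaces $V_k(e,R)$, a computation with fractional exponents (Lemma \ref{lemma:local}), and a norm argument that handles nonabelian groups.
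\item We use any number $k$ of translates. This requires an induction, in which the estimate for $k-1$ factors is specialized at the singularities of the remaining one (Lemma \ref{lemma:special}).
\item We allow points that do not split, by removing them with an error-locator polynomial, as in the Berlekamp--Welch decoder \cite{WB86}.
\end{itemize}

\subsection{A zero estimate}
We say that a pair of integers $(e,R)$ is \emph{$(k,c)$-admissible} for $\beta$ if
\begin{equation}\label{eq:admissible}
1\le e\le R,\qquad e\le c\beta,\qquad R\le c\min\big(p,\ \beta^2,\ \beta(\beta/e)^{k-1}\big).
\end{equation}
If $(e,R)$ is $(k,2^{-k}c)$-admissible, then $(2e,2R)$ is $(k,c)$-admissible. The main ingredient, to be proved in Section \ref{sec:zero}, is:

\begin{proposition}\label{prop:zero}
For every $k\ge1$, there exists $c_k>0$, depending only on $k$ and $M$, with the following property. If $\bB$ is a separated box of side $\beta$ and $(e,R)$ is $(k,c_k)$-admissible for $\beta$, then no nonzero element of $K(x)\otimes V_k(e,R)$ vanishes on $\bB$.
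\end{proposition}

To apply it in the presence of $p$th powers, we expand elements of $\Rc_k$ in the first factor at a ramified place. The coefficients lie in $\Rc_{k-1}$, and $D$ acts as $\partial_\zeta$ plus a derivation of the coefficients.

\begin{lemma}\label{lemma:fractional}
Let $1\le e\le R$ and let $F\in K(x)\otimes V_k(e,R)$ be nonzero. At some ramified place, the expansion of $F$ in the first factor has a fractional exponent, and the least one $\lambda$ satisfies $|\lambda|\ll R$.
\end{lemma}
\begin{proof}
Write $\varphi(z_1)^RF=\sum_sh_s\otimes\xi_s$, with nonzero $h_s\in U_{e+mR}$ and with $\xi_s\in\Rc_{k-1}$ linearly independent over $K$. By Lemma \ref{lemma:curve} \eqref{item:curve1}, we have $(\gamma_P-1)h_1\ne0$ for some $P$. By Lemma \ref{lemma:curve} \eqref{item:curve2} applied to this function, $h_1$ has a fractional exponent at most $n(e+mR)$ at $P$. Dividing by $\varphi^R$, we get $-R\le\lambda\le n(e+mR)$.
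\end{proof}

From now on, let $w=w_0\otimes\dots\otimes w_0$. This is a unit of $\Rc_k$, and $D(w^p)=0$.

\begin{corollary}\label{cor:frobenius}
There exists $c_k'>0$ such that the following holds when $\bB$ is a separated box of side $\beta$ and $(e,R)$ is $(k,c_k')$-admissible for $\beta$. Let $F\in K(x)\otimes V_k(e,R)$, and let $Q\in K(x)[u_1,\dots,u_k]$ have degree at most $e$ in each $u_i$. If $F-Qw^p$ vanishes on $\bB$, then $F=Q=0$.
\end{corollary}
\begin{proof}
If $Q=0$, this is Proposition \ref{prop:zero}. If $F=0$, then $Q(x,\bb)=0$ for all $\bb\in\bB$, so $Q=0$ because $e<\beta$.

Assume that both are nonzero. As $DF-(DQ)w^p$ also vanishes on $\bB$, so does
\[Q\,DF-(DQ)F\in K(x)\otimes V_k(2e,2R).\]
By Proposition \ref{prop:zero}, this element is zero. At the place given by Lemma \ref{lemma:fractional}, let $g\zeta^\lambda$ be the lowest fractional term of $F$ and let $q\zeta^\nu$ be the lowest term of $Q$, where $0\le\nu\le e$ is an integer. The coefficient of $\zeta^{\lambda+\nu-1}$ in $Q\,DF-(DQ)F$ is $(\lambda-\nu)qg$. Since $0<|\lambda-\nu|\ll R\le c_k'p$, this is nonzero by \eqref{eq:nonzero} when $c_k'$ is small enough, a contradiction.
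\end{proof}

\subsection{Proof of Theorem \ref{thm:sumsets} \eqref{item:sumsets1}}
Let $\delta$ be the proportion of pairs $(a,b)$ such that $a+b$ does not split. By averaging over subsets, we may assume that $|A|=|B|=N$.

\subsubsection{Choice of the parameters}
Let $\beta=\lfloor N/(4km^2)\rfloor$. We choose successively subsets $B_1,\dots,B_k\subset B$ of size $\beta$ forming a separated box $\bB$. This is possible because each element already chosen excludes at most $m^2$ elements of $B$. Put
\[J=\Big\lceil\frac{C_1p}{N}\Big\rceil,\qquad e=\Big\lfloor c_0\,\beta\Big(\frac{N^2}{p}\Big)^{1/(k-1)}\Big\rfloor.\]
Here $C_1$ is large, $c_0$ is small in terms of $C_1$, and the constant $C$ in \eqref{eq:range} is large in terms of both. The lower bound in \eqref{eq:range} implies
\begin{equation}\label{eq:consequence}
N\Big(\frac{N^2}{p}\Big)^{1/(k-1)}\ge C^3\frac{p}{N^2}\ge C^3\qquad\text{and}\qquad N^3\ge C^3p.
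\end{equation}
In particular, $e\ge e_0$ and $e\gg c_0N(N^2/p)^{1/(k-1)}$.

The pair $(2e,J)$ is $(k,c_k')$-admissible for $\beta$. Indeed, $2e\le2c_0\beta\le J$ since $N^2\le p$. The bounds $J\le c_k'p$ and $J\le c_k'\beta^2$ hold for $C$ large, by \eqref{eq:consequence}. Finally, $\beta(\beta/2e)^{k-1}\gg c_0^{1-k}p/N$, which gives the last condition for $c_0$ small.

It suffices to show that $\delta>e/(4N)$, so let us assume the contrary.

\subsubsection{Construction of the approximations}
At most $km\beta\le N/4$ points of $A$ are not regular for $\bB$. By Markov's inequality, there is thus a set $X\subset A$ of at least $N/4$ regular points such that, for $a\in X$, the polynomial
\[\Lambda_a(u)=\prod_{\substack{b\in B\\ a+b\text{ does not split}}}(u-b)\]
has degree at most $2\delta N\le e/2$.

Fix $a\in X$. The polynomials $Q\in K[u_1,\dots,u_k]$ that have degree at most $e$ in each variable and are divisible by $\Lambda_a(u_1)\cdots\Lambda_a(u_k)$ form a space of dimension at least $(e/2)^k$. For such a $Q$, we have $Q(z_1-a,\dots,z_k-a)w\in U_{2e}^{\otimes k}$, and we let
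\[F_Q=Q(u_1,\dots,u_k)\,w^p-\mathcal T_a^J\big(Q(z_1-a,\dots,z_k-a)\,w\big).\]
Let $\bb\in\bB$ and let $\bP$ be above $a+\bb$. Since $J\le p$, \eqref{eq:taylor} gives
\[(F_Q)_{\bb,\bP}\equiv Q(\bb)\big(w(\bP)^p-w(\bP)\big)\pmod{(x-a)^J}.\]
If all the $a+b_i$ split, then $\bP$ is rational and $w(\bP)\in\F_p$. Otherwise, $Q(\bb)=0$. In both cases, the right-hand side is zero.

\subsubsection{Conclusion}
We apply Lemma \ref{lemma:determinant}, with $R=J$, to the family consisting of:
\begin{itemize}
\item the $(e+1)^k$ elements $u_1^{i_1}\cdots u_k^{i_k}w^p$ with $0\le i_1,\dots,i_k\le e$, for which we can take $\Delta_\nu\ll p$;
\item a basis of $V_k(2e,J)$, which has $O(e^{k-1}J)$ elements, with $\Delta_\nu\ll J$ by \eqref{eq:degree}.
\end{itemize}
By Corollary \ref{cor:frobenius}, no nontrivial combination of these vanishes on $\bB$. Each $F_Q$ is a $K[x]$-combination of the family, whose first coordinates are the coefficients of $Q$. We can therefore take $s\ge(e/2)^k$, and we obtain $Ne^kJ\ll e^kp+e^{k-1}J^2$. In other words,
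\[N\ll\frac pJ+\frac Je,\]
where the implied constant does not depend on $C_1$, $c_0$ or $C$. As $p/J\le N/C_1$, choosing $C_1$ large leaves $N^2e\ll C_1p$. On the other hand, $N^2e\gg c_0C^3p$ by \eqref{eq:consequence}. This is a contradiction when $C$ is large. \qed

\subsection{From covers to trace functions}

\begin{lemma}\label{lemma:trace}
Let $\Fc$ be an $M$-bounded sheaf of rank $r$, with $p$ large in terms of $M$, and let $|\xi|=1$. For some $c=c(M)>0$, the inequality
\[\Re\big(\overline\xi\,t_\Fc(x)\big)\le(1-c)r\]
holds either for all $x\in\F_p$, or for all $x\in\F_p$ that do not split in a certain cover of complexity $O_M(1)$.
\end{lemma}
\begin{proof}
The eigenvalues of Frobenius are $M!$th roots of unity. Let $\eta$ be such a root closest to $\xi$. Since $r\le M$, the inequality holds unless $\Fc$ is lisse at $x$ and Frobenius acts as the scalar $\eta$. Assume that there exists such a point $x$.

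Twist the representation by the geometrically trivial character that sends the Frobenius of degree one to $\eta^{-1}$. Its kernel then defines a Galois extension of $\F_p(z)$ of degree at most $M\cdot M!$, in which all these points split completely. In particular, its field of constants is $\F_p$. It is nontrivial because $\Fc$ is not geometrically trivial. It is tame with at most $M$ branch points, so its genus is $O_M(1)$.
\end{proof}

Theorem \ref{thm:sumsets} \eqref{item:sumsets2} follows from part \eqref{item:sumsets1}, by choosing $\xi$ so that the sum is a nonnegative multiple of $\xi$.

\subsection{Proof of Theorem \ref{thm:intervals}}
Choose $k$ with $1/(k-1)\le\varepsilon$, so that $k/(3k-1)\le1/3+\varepsilon/9$. Then $N=\lceil|I|/2\rceil$ satisfies \eqref{eq:range} for $p$ large. Let $A$ consist of the first $N$ points of $I$, and let $B=\{0,\dots,N-1\}$. We have $A+B\subset I$, and every point has at most $N$ representations as $a+b$. By Theorem \ref{thm:sumsets}, the number of points of $I$ that do not split is thus $\gg N(N^2/p)^\varepsilon$. This is \eqref{item:intervals1}, and \eqref{item:intervals2} follows by Lemma \ref{lemma:trace}. \qed

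\begin{remark}
The primality of the field enters through the condition $R\le cp$ in \eqref{eq:admissible}, which lets us use \eqref{eq:nonzero}. In Example \ref{ex:subfield}, we would need $J$ larger than the characteristic. The weakness of the saving comes from the condition $\deg\Lambda_a\le e/2$, where $e$ has to be small compared with $\beta$.
\end{remark}

\section{The zero estimate (Proposition \ref{prop:zero})}\label{sec:zero}

We argue by induction on $k$, after four lemmas.

\subsection{Specialization}
Call a regular point $x_0$ \emph{$(e,R)$-exceptional} for $\bB$ if some nonzero $g\in V_k(e,R)$ satisfies $g(\bP)=0$ for all $\bb\in\bB$ and all $\bP$ above $x_0+\bb$.

\begin{lemma}\label{lemma:special}
Assume that Proposition \ref{prop:zero} holds for $k$. If $\bB$ is a separated box of side $\beta$ and $(e,R)$ is $(k,2^{-k}c_k)$-admissible for $\beta$, then there are $O(R/e)$ points that are $(e,R)$-exceptional for $\bB$.
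\end{lemma}
\begin{proof}
Let $X$ be a finite set of exceptional points, and let $g$ correspond to $x_0\in X$. For every monomial $Q$ of degree at most $e$ in each $z_i$, we have
\[\mathcal T_{x_0}^R(Qg)\in K[x]\otimes V_k(2e,2R).\]
By \eqref{eq:taylor}, all its expansions above $x_0$ are divisible by $(x-x_0)^R$. The values of these elements at $x=x_0$ are the $Qg$, which are linearly independent. By assumption, Lemma \ref{lemma:determinant} applies to a basis of $V_k(2e,2R)$, and it gives $|X|e^kR\ll e^{k-1}R^2$.
\end{proof}

\subsection{Relations of small degree}
We write $K[x]_\Delta$ for the space of polynomials of degree at most $\Delta$.

\begin{lemma}\label{lemma:siegel}
Let $1\le e\le R$, with $R/p$ small enough. If a nonzero element of $K(x)\otimes V_k(e,R)$ vanishes on $\bB$, then so does a nonzero element of $K[x]_\Delta\otimes V_k(2e,2R)$, for some $\Delta\ll R$.
\end{lemma}
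\begin{proof}
Let $F$ be the given element. The elements $Q\,D^iF$, where $0\le i<R$ and $Q$ is a monomial in $z_2,\dots,z_k$ of degree at most $e$ in each variable, lie in $K(x)\otimes V_k(2e,2R)$ and vanish on $\bB$.

They are linearly independent over $K(x)$. Indeed, let $g\zeta^\lambda$ be the lowest fractional term of $F$ given by Lemma \ref{lemma:fractional}. By \eqref{eq:nonzero}, the lowest fractional term of $D^iF$ is
\[\lambda(\lambda-1)\cdots(\lambda-i+1)\,g\,\zeta^{\lambda-i}.\]
In a sum $\sum_iQ_iD^iF$ with $Q_i\in K(x)[z_2,\dots,z_k]$, the largest $i$ with $Q_i\neq0$ thus contributes a term that cannot cancel.

Let $F_1,\dots,F_d$ be a basis of $V_k(2e,2R)$. By the above and Lemma \ref{lemma:V} \eqref{item:V1}, the matrix $(\varphi_\bb^{2R}\tau_{\bb,\bj}(F_\nu))$ has a kernel of dimension $\kappa\ge e^{k-1}R\gg d$ over $K(x)$. By \eqref{eq:degree}, its entries have degree at most some $\Delta_0\ll R$. A vector in $K[x]_\Delta^d$ lies in the kernel as soon as it is annihilated by $d-\kappa$ independent rows. This amounts to at most $(d-\kappa)(\Delta+\Delta_0+1)$ linear conditions on $d(\Delta+1)$ unknowns, so there is a nonzero solution for $\Delta=\lceil d\Delta_0/\kappa\rceil$.
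\end{proof}

\subsection{Two fractional exponents}

\begin{lemma}\label{lemma:local}
Let $S\ge1$, and let $h_0,\dots,h_S$ be power series in $\zeta^{1/n}$ and $y^{1/n}$ with coefficients in a $K$-vector space. Assume that $\zeta^\lambda y^\mu$ occurs in $h_S$, where $\lambda\notin\Z$, $0<\mu<1$ and $n(\lambda+2S)<p$. Then
\[\sum_{r=0}^S(\partial_\zeta+\partial_y)^rh_r\]
contains a monomial in which the exponent of $\zeta$ is at most $2\lambda-S$.
\end{lemma}
\begin{proof}
Put $\partial=\partial_\zeta+\partial_y$. Let $h_r^*$ be the sum of the terms of $h_r$ of total degree $\lambda+\mu-S+r$ whose exponent of $\zeta$ lies in $\lambda+\Z$. Then $\Phi=\sum_r\partial^rh_r^*$ is the part of the given series of total degree $\lambda+\mu-S$ with exponent of $\zeta$ in $\lambda+\Z$.

In $h_r^*$, the exponents of $y$ are nonnegative and lie in $\mu+\Z$, so they are at least $\mu$. This has two consequences. First, the coefficient of $\zeta^\lambda y^{\mu-S}$ in $\Phi$ is $\mu(\mu-1)\cdots(\mu-S+1)$ times that of $\zeta^\lambda y^\mu$ in $h_S$. Hence $\Phi\ne0$ by \eqref{eq:nonzero}. Second, the exponents of $\zeta$ in $h_r^*$ are at most $\lambda-S+r$. In particular, $h_r^*=0$ when $r<r_0:=\max(0,\lceil S-\lambda\rceil)$.

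We can therefore write $\Phi=\partial^{r_0}\Psi$ with $\Psi=\sum_{r\ge r_0}\partial^{r-r_0}h_r^*\ne0$. The least exponent $\alpha$ of $\zeta$ in $\Psi$ is fractional and satisfies $-S\le\alpha\le\lambda$. By \eqref{eq:nonzero}, we have $\alpha(\alpha-1)\cdots(\alpha-r_0+1)\ne0$ in $K$. Thus, the exponent $\alpha-r_0\le2\lambda-S$ occurs in $\Phi$.
\end{proof}

\subsection{Wronskians}
The following is a special case of \cite[Theorem 17]{GK16}, in the form used in \cite[Section 4.3]{Coc26}. We include the short proof.

\begin{lemma}\label{lemma:wronskian}
Let $H\in K[x,u]$ be nonzero, with $\deg_uH\le d$ and $\deg_xH\le d'<p$. Let $\rho\in K$ and $T\ge d$. If $H(x,b)$ is divisible by $(x+b-\rho)^T$ for $\beta'$ distinct values of $b\in K$, then $(\beta'-d)(T-d)\le(d+1)d'$.
\end{lemma}
\begin{proof}
The coefficients of $H$ as a polynomial in $u$ span a subspace of $K[x]_{d'}$ of dimension at most $d+1$. It has a basis of polynomials with distinct degrees, all less than $p$. The Wronskian $W$ of this basis is nonzero, since its leading coefficient is a nonzero multiple of the Vandermonde determinant of the degrees. Moreover, $\deg W\le(d+1)d'$.

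For all but at most $d$ values of $b$, the polynomial $H(x,b)$ is nonzero and can be taken as the first element of a basis. This changes $W$ by a nonzero constant, and shows that $(x+b-\rho)^{T-d}$ divides $W$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:zero}}
Note that $\beta\ge1/c_k$ by \eqref{eq:admissible}. If $k=1$, then $e\le R\le c_1\beta$, and it suffices to apply Lemma \ref{lemma:lowdegree} to $\varphi(z_1)^RF$.

Let $k\ge2$ and assume the statement for $k-1$. We will fix a large constant $C_2$, and then take $c_k$ small in terms of $C_2$. Implied constants depend on neither. Suppose that the conclusion fails. By Lemma \ref{lemma:siegel}, a nonzero
\[F\in K[x]_\Delta\otimes V_k(2e,2R),\qquad\Delta\ll R,\]
vanishes on $\bB$.

\subsubsection{The leading coefficient}
Let $\mathcal W=K[x]_\Delta\otimes U_{2e}^{\otimes k}$. Since $\theta=D-\partial_x$ and $\partial_x$ preserves $\mathcal W$, we can write
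\[F=\sum_{r=0}^SD^rf_r,\qquad f_r\in\mathcal W,\quad S\le2R,\]
and we take $S$ minimal. By Lemma \ref{lemma:lowdegree}, $S\ge1$. By minimality, $Df_S\notin\mathcal W$, so $f_S\notin K[x]_\Delta\otimes(U_{2e}^\flat)^{\otimes k}$.

After renumbering the factors, there are thus a ramified place $P'$ and an exponent $0<\mu<1$ such that $y^\mu$ has a nonzero coefficient in the expansion of $f_S$ in the \emph{second} factor at $P'$, where $y=z_2-z(P')$. Applying a suitable linear form in the factors $3,\dots,k$ to this coefficient, we obtain a nonzero element
\[g\in K[x]_\Delta\otimes U_{2e}\]
involving only $x$ and the first factor.

By Lemma \ref{lemma:curve} \eqref{item:curve1}, we have $(\gamma_P-1)g\ne0$ for some ramified place $P$. Let $\rho=z(P)$. The norm of $(\gamma_P-1)g$ is a nonzero polynomial in $x$ and $z_1$, which we write as $H(x,u_1)$ using $z_1=x+u_1$. It satisfies
\begin{equation}\label{eq:degH}
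\deg_uH\le2ne,\qquad\deg_xH\le n\Delta+2ne\ll R.
\end{equation}

\subsubsection{Use of the induction hypothesis}
Let
\[T=\big\lceil C_2\,e\,(1+R/\beta)\big\rceil,\qquad\bB'=B_2\times\dots\times B_k.\]
By \eqref{eq:admissible}, we have
\[T\ll C_2R\le C_2c_k\min(p,\beta^2)\qquad\text{and}\qquad T\ll C_2c_k\,\beta(\beta/e)^{k-2}.\]
For $c_k$ small, $(2e,2T)$ is therefore $(k-1,2^{1-k}c_{k-1})$-admissible for $\beta$.

Since $\bB$ is separated, the points $x_b=\rho-b$ with $b\in B_1$ are regular for $\bB'$. By Lemma \ref{lemma:special}, the number of those that are $(2e,2T)$-exceptional for $\bB'$ is
\[\ll T/e\ll C_2(1+R/\beta)\ll C_2c_k\beta.\]
Hence, at least $\beta/2$ of them are not exceptional. Fix such a point $x_b$.

We denote by a tilde the operation of expanding the first factor at $P$ in powers of $\zeta=z_1-\rho$ and substituting $x=x_b+\zeta$. With $\theta'=\partial_2+\dots+\partial_k$, we get
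\begin{equation}\label{eq:Ftilde}
\widetilde F=\sum_{r=0}^S(\partial_\zeta+\theta')^r\widetilde f_r,
\end{equation}
where each $\widetilde f_r$ is a power series in $\zeta^{1/n}$ with coefficients in $U_{2e}^{\otimes(k-1)}$. We claim that
\begin{equation}\label{eq:claim}
\text{every exponent of }\zeta\text{ in }\widetilde F\text{ is at least }2T-S.
\end{equation}

Otherwise, let $g_s\zeta^s$ be the lowest term, with $s<2T-S$. The exponents in $\partial_\zeta^{r-j}\theta'^j\widetilde f_r$ are at least $j-S$, so only those terms with $j<2T$ contribute to $g_s$. Thus, $g_s\in V_{k-1}(2e,2T)$.

Let $\bb'\in\bB'$ and let $\bP'$ be above $x_b+\bb'$. Expand the factors $2,\dots,k$ of $\widetilde F$ at $\bP'$ and substitute $z_i=x_b+b_i'+\zeta$. The result is zero, because $F$ vanishes on the leaf $(b,\bb')$. All the coefficients of $\widetilde F$ are regular at $\bP'$, so the coefficient of $\zeta^s$ in this result is $g_s(\bP')$. It follows that $g_s(\bP')=0$ for all $\bP'$, which makes $x_b$ exceptional. This proves \eqref{eq:claim}.

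\subsubsection{Conclusion}
We now also expand the second factor in \eqref{eq:Ftilde} at $P'$. Since $\partial_3+\dots+\partial_k$ acts only on the coefficients, the binomial formula gives
\[\widetilde F=\sum_{r=0}^S(\partial_\zeta+\partial_y)^rh_r,\]
where the $h_r$ are power series in $\zeta^{1/n}$ and $y^{1/n}$, and $h_S=\widetilde f_S$.

Suppose that $\widetilde g$ has a fractional exponent $\lambda<T$. By the definition of $g$, the monomial $\zeta^\lambda y^\mu$ occurs in $h_S$. Moreover, $n(\lambda+2S)<p$ for $c_k$ small. By Lemma \ref{lemma:local}, $\widetilde F$ has an exponent of $\zeta$ at most $2\lambda-S<2T-S$, contradicting \eqref{eq:claim}.

Hence, the expansion of $(\gamma_P-1)g$ is divisible by $\zeta^T$. Its conjugates lie in $K[x]\otimes\Oc$, so their expansions have nonnegative exponents. Taking the product, we find that $H(x,b)$ is divisible by $(x+b-\rho)^T$.

This holds for at least $\beta/2$ values of $b$. For $C_2\ge4n$ and $c_k$ small, we have $2ne\le\min(\beta/4,T/2)$ and $\deg_xH<p$. Lemma \ref{lemma:wronskian} and \eqref{eq:degH} then give $\beta T\ll eR$. Since $\beta T\ge C_2eR$, this is impossible when $C_2$ is large enough. \qed

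\section{Examples}\label{sec:examples}

We finally deduce the statements of the introduction. Throughout, $M\ge2$ and $0<\varepsilon<1/6$ are fixed, $p$ is large in terms of them, and $I\subset\F_p$ is an interval with $p^{1/3+\varepsilon}\le|I|\le p^{1/2}$. Note that $|I|(|I|^2/p)^\varepsilon\ge p^{(1-\varepsilon)/3}$, so a bounded number of points of $I$ can be ignored.

\subsection{Multiplicative characters}

\begin{proposition}\label{prop:kummer}
Let $\chi$ be a character of $\F_p^\times$ of order $d\le M$, and let $f\in\F_p(X)$ have degree at most $M$ and not be a $d$th power in $\overline\F_p(X)$. For every $\eta\in\C^\times$, the number of $x\in I$ such that $f(x)\in\F_p^\times$ and $\chi(f(x))\ne\eta$ is $\gg_{M,\varepsilon}|I|(|I|^2/p)^\varepsilon$.
\end{proposition}
\begin{proof}
We may assume that $\chi\circ f$ takes the value $\eta$. Let $a\in\F_p^\times$ satisfy $\chi(a)=\eta$. Every $x$ with $\chi(f(x))=\eta$ splits completely in the extension of $\F_p(z)$ generated by a $d$th root of $f(z)/a$. This extension is therefore geometrically connected. It is nontrivial and has bounded degree and genus, so Theorem \ref{thm:intervals} applies.
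\end{proof}

For the Legendre symbol and $\eta=\pm1$, this gives the theorem stated in the introduction. It also applies to $f=(X+h_1)\cdots(X+h_r)$, for any distinct $h_1,\dots,h_r\in\F_p$ with $1\le r\le M$.

\subsection{Points on hyperelliptic curves}

\begin{corollary}
If $f\in\F_p[X]$ is nonconstant, squarefree and of degree at most $M$, then the curve $y^2=f(x)$ has $\gg_{M,\varepsilon}|I|(|I|^2/p)^\varepsilon$ rational points with $x\in I$. In particular, every elliptic curve $y^2=x^3+ax+b$ over $\F_p$ has a rational point with $0\le x\le p^{1/3+\varepsilon}$.
\end{corollary}
\begin{proof}
Apply Proposition \ref{prop:kummer} to the Legendre symbol, with $\eta=-1$.
\end{proof}

\subsection{Factorization of polynomials}

\begin{corollary}
Let $F\in\F_p[X,Y]$ be absolutely irreducible, of total degree at most $M$ and of degree at least $2$ in $Y$. Then $F(x,Y)$ has an irreducible factor of degree at least $2$ over $\F_p$ for $\gg_{M,\varepsilon}|I|(|I|^2/p)^\varepsilon$ values of $x\in I$.
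\end{corollary}
\begin{proof}
The normalization of the projective closure of $F=0$ is a cover of bounded complexity. Outside the boundedly many zeros of the leading coefficient and of the discriminant of $F$ in $Y$, a point $x$ splits if and only if $F(x,Y)$ is a product of linear factors.
\end{proof}

\subsection{Galois covers}

\begin{corollary}
Let $\Cc\to\PP^1$ be a cover of complexity at most $M$ that is Galois over $\F_p$, with group $G$. The Frobenius conjugacy classes at the unramified points of $I$ generate $G$.
\end{corollary}
\begin{proof}
They generate a normal subgroup $G'$, and every unramified point of $I$ splits in $\Cc/G'\to\PP^1$. By Theorem \ref{thm:intervals}, this cover must have degree $1$.
\end{proof}

When $G$ is perfect, for instance $G=\SL_2(\F_\ell)$ with $\ell\ge5$, the cover has no nontrivial abelian subcover. This case of the statement therefore cannot be reduced to sums of multiplicative characters.

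\end{document}
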